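\documentclass[a4paper]{amsart}
\usepackage{a4wide,amsmath,amssymb,enumerate}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\ML}{\mathrm{ML}}
\newcommand{\Mod}{\mathrm{Mod}}
\newcommand{\UE}{\mathcal{UE}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\dist}{\mathrm{dist}}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Corollary}[Theorem]{Corollary}
\newtheorem{introthm}{Theorem}
\numberwithin{equation}{section}

\begin{document}

\title{On the limit set of the mapping class group of a non-orientable surface}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider a non-orientable surface of Euler characteristic at most $-2$, and the set of measured laminations without one--sided closed leaves, which is the cone over the limit set of the mapping class group. Let $D$ be the dimension of the space of measured laminations and $\delta$ the growth exponent of simple closed curves. We show that the Hausdorff dimension of this set lies between $\delta+(D-\delta)/D$ and $\delta+(D-\delta)/2$, that it is never an integer, and that it is always strictly larger than $\delta$. Thus Gendulphe's conjecture that the two numbers agree fails on every such surface. The lower bound rests on an inequality for projective attractors conjectured by De Leo, which we prove in every dimension for separated, Zariski dense systems.
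\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Motivations and statements of results}\label{intro}

In this paper we study the action of the mapping class group $G=\Mod(N)$ of a non-orientable surface $N=N_{k,n}$, with $k$ crosscaps and $n\geqslant0$ punctures, on its space $\ML$ of measured laminations. We always assume $\chi(N)\leqslant-2$, so the first example is the thrice-punctured projective plane $N_{1,3}$. We write $D=3k+2n-6$ for the dimension of $\ML$.

In their work on type-preserving representations of $\pi_1(N_{1,3})$, Maloni, Palesi and Yang \cite{MPY} find a picture close to the orientable one, and they point to the growth of simple closed curves as a place where the two theories separate. On an orientable surface the limit set of the mapping class group is the whole sphere of projective laminations, and by Mirzakhani \cite{Mir} the growth exponent of simple closed curves is the dimension of the cone over it. On $N$ the cone over the limit set is the set $\ML^+$ of laminations with no one--sided closed leaf \cite{EGPS}. It has measure zero \cite{DN}, and the number of curves of length at most $L$ is $o(L^D)$ \cite{Gen}. By analogy with geometrically finite Kleinian groups, Gendulphe \cite[Section 2]{Gen} conjectured that the growth exponent is still the dimension of this cone, now in the sense of Hausdorff. We show that this is never the case, and we bound the difference from both sides.

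The main tools are semigroups of mapping classes which act linearly on a cone of $\ML$, the Ledrappier--Young formula, the Brascamp--Lieb inequality, and Minsky's description of the thin part of Teichm\"uller space. The questions of \cite{MPY} on character varieties are not treated here.

\subsection{Dimension of the limit set}

Fix a finite collection $\sigma$ of simple closed curves which fill $N$. Put $|g|=i(g\sigma,\sigma)$ and
$$\delta=\limsup_{L\to\infty}\frac{\log\#\{g\in G : |g|\leqslant L\}}{\log L}.$$
Dimensions in $\ML$ are taken with respect to the Euclidean metrics of the train track charts, and the upper box dimension $\overline{\dim}_B$ of a cone is that of its bounded part.

\begin{introthm}\label{main}
For every non-orientable surface $N$ with $\chi(N)\leqslant-2$ we have $D-1<\delta<D$ and
$$\delta+\frac{D-\delta}{D}\;\leqslant\;\dim_H\ML^+\;\leqslant\;\overline{\dim}_B\,\ML^+\;\leqslant\;\delta+\frac{D-\delta}{2}.$$
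In particular $\dim_H\ML^+$ is not an integer, and it is strictly larger than $\delta$.
\end{introthm}

For $N_{1,3}$ the limit set is modeled on the Rauzy gasket. Its dimension has been estimated by Pollicott--Sewell \cite{PS}, among others, and identified with an affinity exponent by Jurga \cite{Jur} and Jiao--Li--Pan--Xu \cite{JLPX}. These identifications use dimension theory in the projective plane. In higher dimensions, the closest result that we know is due to Skripchenko--Troubetzkoy \cite{ST}: minimal interval exchanges with flips have Hausdorff codimension in $(0,1]$. We do not determine the exact value of $\dim_H\ML^+$. We expect it to be an affinity exponent in general.

\subsection{Growth of simple closed curves}

The number $\delta$ is also the growth exponent of curves.

\begin{introthm}\label{growth}
Let $\gamma_0$ be a one--sided or two--sided simple closed curve on $N$, and let $X$ be a complete hyperbolic metric of finite area. Then
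$$\lim_{L\to\infty}\frac{\log\#\{\gamma\in G\cdot\gamma_0 : \ell_X(\gamma)\leqslant L\}}{\log L}=\delta<\dim_H\ML^+.$$
Hence Gendulphe's conjecture fails for every $N$, $X$ and $\gamma_0$.
\end{introthm}

For $N_{1,3}$ exact asymptotics are due to Gamburd--Magee--Ronan \cite{GMR} and Magee \cite{Mag}, and the inequality can be read from the numerical estimates for the Rauzy gasket. Khan \cite{Khan} proved purely exponential growth of orbits in a modified Teichm\"uller metric. The content of Theorem \ref{growth} is the comparison with the dimension, for all surfaces.

\subsection{Projective attractors}

De Leo \cite{DL} conjectured that the dimension of the attractor of a system of projective maps of $\PP(\R^D)$ is at least $(D-1)/D$ times the growth exponent of the norms. We prove the following case, in every dimension.

Let $U\subset\R^D$ be an open convex cone whose closure $\overline U$ contains no line. Let $\cW$ be a finite set of matrices of determinant $\pm1$ such that, apart from the origin, the cones $A\overline U$, $A\in\cW$, are pairwise disjoint and contained in $U$. The \emph{attractor} of $\cW$ is the unique non-empty compact set $K\subset\PP(U)$ with $K=\bigcup_{A\in\cW}AK$. Let $s(\cW)$ be the abscissa of convergence of $\sum\|A\|^{-s}$, where the sum is over the semigroup generated by $\cW$.

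\begin{introthm}\label{deleo}
Suppose that $\cW$ is strongly irreducible and that $K$ is not contained in a quadric. (Both hold if $\cW$ generates a Zariski dense semigroup of $\mathrm{SL}_D(\R)$.) Then
$$\dim_HK\geqslant\frac{D-1}{D}\,s(\cW).$$
\end{introthm}

The idea of deducing projection estimates from Brascamp--Lieb inequalities appears in the work of B\'enard and He \cite{BH}.

\subsection{Organization of the paper}

In Section \ref{back} we recall the background. In Section \ref{cones} we count curves in a cone and prove that $\delta>D-1$. In Section \ref{proj} we prove Theorem \ref{deleo}. In Section \ref{linear} we construct linear semigroups in $G$ and obtain the lower bound of Theorem \ref{main}. Finally, in Section \ref{thin} we study the thin part of Teichm\"uller space and complete the proofs of Theorems \ref{main} and \ref{growth}.

\section{Measured laminations on non-orientable surfaces}\label{back}

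A \emph{curve} is an isotopy class of simple closed curves which do not bound a disk, a punctured disk or a M\"obius strip. A \emph{cone} in $\ML$ is a subset of $\ML\setminus\{0\}$ invariant under scaling, and closures of cones are taken in $\ML\setminus\{0\}$. We write $A\lesssim B$ for $A\leqslant CB$, and $A\asymp B$ if also $B\lesssim A$.

\subsection{Laminations}

Let $S$ be the orientation cover of $N$ and $\iota$ its deck involution. We identify $\ML$ with the set of $\iota$--invariant laminations of $S$, and divide intersection numbers by $2$. The space $\ML$ has an integral piecewise linear structure in which curves are integral points. The Thurston measure $\mu$ is the Lebesgue measure of the charts. It is $G$--invariant and homogeneous of degree $D$. See \cite{Gen,EGPS,PP}.

We regard $\sigma$ as a formal sum of curves and put $\|\lambda\|=i(\lambda,\sigma)$. This is comparable to the length of $\lambda$ in any fixed hyperbolic metric. The sets $\{|g|\leqslant L\}$ are finite and $|g^{-1}|=|g|$. By compactness,
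$$i(\lambda,\eta)\lesssim\|\lambda\|\|\eta\|,\qquad \|g\lambda\|\lesssim|g|\|\lambda\|,\qquad |gh|\lesssim|g||h|.$$
If $|g_j|\to\infty$, then along a subsequence each summand of $g_j\sigma/|g_j|$ converges. The limits do not intersect each other, since $i(g_j\sigma,g_j\sigma)$ is constant. So their sum is a lamination $\xi$ with $\|\xi\|=1$, and we write $g_j\sigma/|g_j|\to\xi$. We will pass to such subsequences without comment.

The metric
$$\dist(\lambda,\lambda')=\max_{\|\zeta\|=1}|i(\lambda,\zeta)-i(\lambda',\zeta)|$$
is bi-Lipschitz equivalent to the Euclidean metrics of the charts. Indeed, one inequality is the Lipschitz estimate of \cite{LS} on $S$, and the other holds because finitely many intersection numbers give a piecewise linear embedding of $\ML$. Each $g\in G$ is $O(|g|)$--Lipschitz for $\dist$.

Let $\UE$ be the cone of laminations $\lambda\in\ML$ whose lift to $S$ is filling and uniquely ergodic. Equivalently, the only laminations of $S$ which do not intersect this lift are its multiples. This is a $G_\delta$ set contained in $\ML^+$, and
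\begin{equation}\label{ue}
\lambda\in\UE,\quad i(\lambda,\zeta)=0\quad\Longrightarrow\quad\zeta\in\R_{\geqslant0}\,\lambda .
\end{equation}
A pseudo-Anosov element of $G$ has an attracting and a repelling lamination in $\UE$, and acts on projective laminations with north--south dynamics.

\begin{Theorem}[Erlandsson--Gendulphe--Pasquinelli--Souto \cite{EGPS}]\label{egps}
The group $G$ contains pseudo-Anosov elements, and it acts minimally on the projectivization of the closed set $\ML^+$.
\end{Theorem}

In particular, every open cone which meets $\ML^+$ contains the attracting lamination of a pseudo-Anosov element.

\subsection{Teichm\"uller space}

The Teichm\"uller space $\cT(N)$ is the fixed set of $\iota$ in $\cT(S)$. It is convex for the Teichm\"uller metric $d$, and its geodesics have $\iota$--invariant foliations. Fix a base point $o$. For $x\in\cT(N)$, let $|\lambda|_x^2$ be half the extremal length of the lift of $\lambda$. We will use the formulas of Kerckhoff \cite{Ker} and Gardiner--Masur \cite{GM},
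\begin{equation}\label{ext}
e^{d(x,y)}=\max_{\lambda\neq0}\frac{|\lambda|_y}{|\lambda|_x},\qquad|\lambda|_x=\max_{|\zeta|_x=1}i(\lambda,\zeta).
\end{equation}
Both maxima are attained at $\iota$--invariant laminations. Along the ray from $o$ determined by $\lambda$ we have $|\lambda|_x=e^{-d(o,x)}|\lambda|_o$. Since $|\cdot|_o\asymp\|\cdot\|$, the first formula gives
\begin{equation}\label{compare}
e^{d(o,go)}\asymp|g|.
\end{equation}

\subsection{Short representatives}

The next lemma compares the growth of curves with that of $G$.

\begin{Lemma}\label{short}
Let $\gamma_1,\dots,\gamma_p$ be disjoint curves. For every $g\in G$ there is $g'\in G$ with $g'\gamma_i=g\gamma_i$ for all $i$ and $|g'|\lesssim\sum_i\|g\gamma_i\|$.
\end{Lemma}

\begin{proof}
Put $L=\sum\|g\gamma_i\|$. Realize all curves as geodesics of $o$, and let $\Gamma_0=\bigcup g\gamma_i$. The connected graph $\Gamma_0\cup\sigma$ has length $O(L)$, and its faces are disks with at most one puncture. As long as possible, delete an edge outside $\Gamma_0$ which either has a free end or separates two distinct faces that are not both punctured. This preserves the properties just stated.

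In the final graph $\Gamma$, an unpunctured face is the only face in its component of $N\setminus\Gamma_0$. So $\Gamma$ has a bounded number of faces and no vertex of valence one. Up to homeomorphism there are therefore finitely many possibilities for $\Gamma$ together with the curves $g\gamma_i$. For each possibility fix a model, coming from some $g_0\in G$. Let $\psi$ take the model to $\Gamma$, and put $g'=\psi g_0$. Then $g'\gamma_i=g\gamma_i$. The curves of $g'\sigma$ are homotopic to loops which cross each edge of $\Gamma$ a bounded number of times, so $|g'|\lesssim L$.
\end{proof}

\section{Curves in a cone}\label{cones}

In this section we show that $\ML^+$ is nowhere contained in a hypersurface. The argument is a version of the gap criterion of Dal'bo--Otal--Peign\'e \cite{DOP}.

Let $\gamma$ be a curve whose complement $N_\gamma$ is connected and orientable. It is one--sided if $k$ is odd and two--sided if $k$ is even. Let $H$ be its stabilizer.

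\begin{Lemma}\label{diverge}
The series $\sum_{h\in H}|h|^{-(D-1)}$ diverges.
\end{Lemma}

\begin{proof}
It suffices to find $\gtrsim L^{D-1}$ elements of $H$ with $|h|\lesssim L$, for all large $L$. The space of laminations of $N_\gamma$ has dimension $D'=D-1$ if $k$ is odd and $D'=D-2$ if $k$ is even, and $D'\geqslant2$. Fix a curve $\alpha_0$ in $N_\gamma$. By \cite{Mir} there are $\gtrsim L^{D'}$ curves $\alpha\in H\alpha_0$ with $\|\alpha\|\leqslant L$. By Lemma \ref{short}, each one is $h_\alpha\alpha_0$ for some $h_\alpha\in H$ with $|h_\alpha|\lesssim L$. This settles the odd case.

If $k$ is even, let $T$ be a Dehn twist about $\gamma$. The elements $T^jh_\alpha$ with $0\leqslant j\leqslant L$ are distinct, and
$$|T^jh_\alpha|\leqslant|h_\alpha|+j\,i(h_\alpha\sigma,\gamma)\,i(\gamma,\sigma)=|h_\alpha|+j\|\gamma\|^2\lesssim L.\qedhere$$
\end{proof}

\begin{Proposition}\label{many}
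Let $O$ be an open cone which meets $\ML^+$. There is $\delta_0>D-1$ such that, for large $L$, the cone $O$ contains $\gtrsim L^{\delta_0}$ two--sided curves of one type and of norm at most $L$. In particular $\delta>D-1$.
\end{Proposition}

\begin{proof}
Let $\phi$ be pseudo-Anosov with attracting lamination in $O$, and let $Z=\{\zeta:i(\zeta,\gamma)=0\}$. By \eqref{ue}, there are closed conical neighborhoods $B\subset O$ and $B^-$ of the attracting and repelling laminations of $\phi$ such that $i(\eta,\zeta)\gtrsim\|\eta\|\|\zeta\|$ for $\eta\in B\cup B^-$ and $\zeta\in Z$. Note that $\gamma\in Z$.

As $h$ tends to infinity in $H$, every limit of $h^{-1}\sigma/|h|$ lies in $Z$. So for $\eta\in B$ and $|h|$ large we have $\|h\eta\|=i(\eta,h^{-1}\sigma)\gtrsim|h|\|\eta\|$, whereas $i(h\eta,\gamma)=i(\eta,\gamma)$. Hence there is a finite symmetric set $E\subset H$, containing the identity, such that $hB$ misses $B\cup B^-$ for $h\notin E$. Fix $m$ such that $\phi^m$ maps the complement of $B^-$ into $B$.

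Let $H'$ be a maximal subset of $H\setminus E$ with $h^{-1}h'\notin E$ for all distinct $h,h'\in H'$. The cones $\phi^mhB$, $h\in H'$, are pairwise disjoint and contained in $B$. Since $H\setminus E\subset H'E$, the series of Lemma \ref{diverge} also diverges over $H'$. Choose $C>1$ with $\|\phi^mh\eta\|\leqslant C|h|\|\eta\|$ for all $h$ and $\eta$. Then there are a finite set $F\subset H'$ and $\delta_0>D-1$ with
$$\sum_{h\in F}(C|h|)^{-\delta_0}=1.$$
Give the letter $\phi^mh$ the weight $C|h|$, and consider the words whose weight reaches $L$ exactly at their last letter. Their weights are $\asymp L$, and the sum of the $(-\delta_0)$-th powers of these weights is $1$. So there are $\asymp L^{\delta_0}$ such words, and they map $B$ to disjoint cones. We apply them to a two--sided curve in $B$, which exists by north--south dynamics. Finally, Lemma \ref{short} gives $\delta\geqslant\delta_0$.
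\end{proof}

\begin{Corollary}\label{fat}
If an open cone $O$ meets $\ML^+$, then $O\cap\ML^+$ is not contained in a polyhedral cone of dimension $D-1$. If $O$ lies in a linear chart, then $O\cap\ML^+$ is not contained in a quadric.
\end{Corollary}

\begin{proof}
Two--sided curves are integral points of $\ML^+$. The sets in the statement contain only $O(L^{D-1})$ integral points of norm at most $L$.
\end{proof}

\section{Dimension of projective attractors}\label{proj}

In this section we prove Theorem \ref{deleo}, whose notation and hypotheses we keep. Put $m=D-1$. The matrices of $\cW$ contract the Hilbert metric of $\PP(U)$ uniformly. So every element of the semigroup is proximal, the attracting points of these elements are dense in $K$, and norms grow exponentially with the word length. Let $\mathbf G$ be the Zariski closure of the semigroup in $\mathrm{GL}_D(\C)$, and let $\mathbf G^0$ be its identity component.

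\subsection{Two known results}

Recall that a measure $\nu$ has \emph{exact dimension} $a$ if $\log\nu(B(x,r))/\log r\to a$ as $r\to0$, for almost every $x$.

\begin{Theorem}[Rapaport \cite{Rap}]\label{LY}
Let $p$ be a finitely supported probability measure on $\mathrm{GL}_D(\R)$ whose support generates a strongly irreducible and proximal semigroup. Let $\nu$ be its stationary measure on $\PP(\R^D)$. Let $\chi_0>\dots>\chi_l$ be the Lyapunov exponents, with multiplicities $1,n_1,\dots,n_l$. For $1\leqslant j\leqslant l$ let $V^j$ be the random subspace of vectors with exponent less than $\chi_j$ under the products $A_n\cdots A_1$, so that $V^l=0$.

Then there are numbers $0=a_0,a_1,\dots,a_l$ such that almost surely the image of $\nu$ in $\PP(\R^D/V^j)$ has exact dimension $a_j$, and
$$\sum_{j=1}^l(a_j-a_{j-1})(\chi_0-\chi_j)=H(p)-H'.$$
Here $H(p)$ is the entropy of $p$, and $H'$ is the conditional entropy of the first letter of a random word given its limit point.
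\end{Theorem}

The second result combines the finiteness criterion of \cite{BCCT} with the nonlinear Brascamp--Lieb inequality of \cite{BBBCF}.

\begin{Theorem}[\cite{BCCT,BBBCF}]\label{BL}
Let $\pi_1,\dots,\pi_q$ be smooth submersions from a neighborhood of $x_0\in\R^m$ to $\R^e$, and let $c=m/(qe)\leqslant1$. Suppose that $\dim P\leqslant c\sum_i\dim d_{x_0}\pi_i(P)$ for every subspace $P\subset\R^m$. Then there is a neighborhood $\Omega$ of $x_0$ such that, for all non-negative integrable functions $f_i$,
$$\int_\Omega\prod_i(f_i\circ\pi_i)^c\lesssim\prod_i\Big(\int f_i\Big)^c.$$
\end{Theorem}

\subsection{Projections}

\begin{Lemma}\label{transitive}
The group $\mathbf G^0$ acts transitively on $\PP(\C^D)$.
\end{Lemma}

\begin{proof}
Strong irreducibility and proximality imply that $\mathbf G^0$ is irreducible on $\C^D$. It therefore has a unique closed orbit $Y$ in $\PP(\C^D)$. This orbit spans $\C^D$, and by a theorem of Kostant it is an intersection of quadrics \cite{Lic}. If an element of the semigroup lies in $\mathbf G^0$, then $Y$ contains a point outside its repelling hyperplane, and hence contains its attracting point. Every element has a power in $\mathbf G^0$, so $K\subset Y$. Thus no quadric contains $Y$.
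\end{proof}

\begin{Lemma}\label{share}
Let $\nu$ be a probability measure on $K$ of exact dimension $\alpha$. Let $V\subset\R^D$ have codimension $e+1$, with $0<e<m$. Suppose that, for every $A$ in the semigroup, $A^{-1}V$ meets $\overline U$ only at $0$, and the image of $\nu$ in $\PP(\R^D/A^{-1}V)$ has exact dimension $a$. Then $a\geqslant e\alpha/m$.
\end{Lemma}

\begin{proof}
Call two subspaces transverse if their intersection has the least possible dimension. By Lemma \ref{transitive} and Kleiman's theorem \cite{Kle}, for each subspace $Q\subset\C^D$ the set of $g\in\mathbf G$ such that $gV_\C$ is not transverse to $Q$ has codimension at least one in $\mathbf G$. The Grassmannians have dimension less than $M=D^2$. So, for a generic $M$--tuple in $\mathbf G$, no subspace $Q$ is non-transverse to all of the $M$ translates. The inverses of the semigroup elements are Zariski dense in $\mathbf G$. Hence for every $q$ we can choose $V_1,\dots,V_q$, of the form $A^{-1}V$, such that each subspace is transverse to all but at most $M$ of them.

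Let $\pi_i$ be the projection to $\PP(\R^D/V_i)$, and let $x_0$ be a point of the support of $\nu$. A tangent subspace $P$ at $x_0$ of dimension $j$ corresponds to a subspace $Q\supset x_0$ of dimension $j+1$. If $Q$ is transverse to $V_i$, then $\dim d\pi_i(P)=\min(j,e)$. So, with $c=m/(qe)$,
$$c\sum_i\dim d\pi_i(P)\geqslant\Big(1-\frac Mq\Big)\frac me\min(j,e).$$
For $0<j<m$ this is at least $j$ once $q$ is large. For $j=m$ the left side equals $m$. Thus Theorem \ref{BL} applies on a neighborhood $\Omega$ of $x_0$.

Fix $\theta>0$. By Egorov's theorem there is a compact set $F\subset\Omega$ with $\nu(F)>0$ such that, for $x\in F$ and small $r$,
$$\nu(B(x,r))\leqslant r^{\alpha-\theta},\qquad(\pi_i)_*\nu\,(B(\pi_ix,r))\geqslant r^{a+\theta}.$$
The $r$--neighborhood of $F$ then has volume $\gtrsim r^{m-\alpha+\theta}$. Its image under $\pi_i$ has volume $\lesssim r^{e-a-\theta}$. Taking for $f_i$ the indicator functions of these images gives
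$$r^{m-\alpha+\theta}\lesssim r^{(e-a-\theta)m/e}.$$
Letting $r$ and then $\theta$ tend to $0$, we get $\alpha\leqslant am/e$.
\end{proof}

\subsection{Proof of Theorem \ref{deleo}}

Let $0<s<s(\cW)$. Since norms grow exponentially, there is $n$ such that the sum $\Sigma$ of $\|A\|^{-s}$ over the words of length $n$ is at least $1$. These words satisfy the hypotheses of the theorem and have the same attractor. Give them the probabilities $p_A=\|A\|^{-s}/\Sigma$. Then
$$H(p)\geqslant s\sum_Ap_A\log\|A\|\geqslant s\chi_0.$$
The stationary measure $\nu$ is supported on $K$. Since the cones are disjoint, we have $H'=0$ in Theorem \ref{LY}. Let $\alpha=a_l$ be the dimension of $\nu$.

Non-zero vectors of $\overline U$ grow at the top rate, so $V^j$ meets $\overline U$ only at $0$. We have $V^j(A_1,A_2,\dots)=A_1^{-1}V^j(A_2,\dots)$, so the law of $V^j$ is stationary for the inverse matrices. Hence, for $j<l$, almost every $V^j$ satisfies the hypotheses of Lemma \ref{share}, with $e=n_1+\dots+n_j$ and $a=a_j$. This gives
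$$a_j\geqslant\frac\alpha m(n_1+\dots+n_j),$$
with equality for $j=l$. The numbers $\chi_0-\chi_j$ increase with $j$, so summation by parts yields
$$s\chi_0\leqslant H(p)=\sum_j(a_j-a_{j-1})(\chi_0-\chi_j)\leqslant\frac\alpha m\sum_jn_j(\chi_0-\chi_j)=\frac\alpha m\,D\chi_0.$$
The last equality holds because the determinants are $\pm1$. As $\chi_0>0$, we conclude that $\dim_HK\geqslant\alpha\geqslant ms/D$. \qed

\section{Linear semigroups of mapping classes}\label{linear}

In this section we find semigroups in $G$ which satisfy the hypotheses of Theorem \ref{deleo} and have exponent close to $\delta$.

\subsection{Bilinear charts}

A lamination in $\UE$ is \emph{maximal} if its complementary regions are triangles and once-punctured monogons.

\begin{Lemma}\label{maximal}
The set $\UE$ contains a maximal lamination.
\end{Lemma}

\begin{proof}
A lamination $\lambda\in\UE$ is carried by a connected train track $\tau$ with the same types of complementary regions: $n$ punctured disks and, say, $b$ disks. Write $\chi=\chi(N)$. The space of weights on $\tau$ has dimension $-\chi(\tau)=b-\chi$, increased by one if $\tau$ is orientable. The index formula gives $b+n\leqslant-2\chi$, with equality only if $\lambda$ is maximal. If $\tau$ is orientable, then every region has an even number of cusps, and $b+n\leqslant-\chi$. We have $D=-3\chi-n$ and $\chi\leqslant-2$. So in both cases, if $\lambda$ is not maximal, the dimension is at most $D-1$.

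Suppose that no lamination of $\UE$ is maximal. Then $\UE$ is covered by countably many closed polyhedral cones of dimension at most $D-1$. By Theorem \ref{egps} it is a dense $G_\delta$ in $\ML^+$. By Baire's theorem, one of these cones contains a non-empty open subset of $\ML^+$. This contradicts Corollary \ref{fat}.
\end{proof}

\begin{Lemma}\label{charts}
There are open cones $U$ and $U^*$ which meet $\ML^+$, and linear charts around their closures, with the following properties. The charts identify $U$ and $U^*$ with convex cones of $\R^D$ whose closures contain no line, and
$$i(\lambda,\eta)=\langle\lambda,\eta\rangle>0\qquad\text{for }\lambda\in\overline U,\ \eta\in\overline{U^*}.$$
\end{Lemma}

\begin{proof}
By Lemma \ref{maximal} and Theorem \ref{egps}, there are two non-proportional maximal laminations in $\UE$. Their lifts jointly fill $S$, so they are the two foliations of a quadratic differential $q$ \cite{GM}. It has simple zeros and a simple pole at each puncture, and $\iota^*q=\bar q$.

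Let $\widehat S$ be the compact double cover on which $q=\omega^2$, and let $H^1_-$ be the anti-invariant part of its real cohomology. Near $q$ we use period coordinates \cite{HM,Vee}. The classes of $\mathrm{Re}\,\omega$ and $\mathrm{Im}\,\omega$ give linear charts of $\ML(S)$ around the two foliations, with values in $H^1_-$. The intersection number is the area of the differential, so in these charts it is a constant multiple of the cup product.

Now $\iota$ lifts to an orientation-reversing involution of $\widehat S$ taking $\omega$ to $\bar\omega$. Its two eigenspaces in $H^1_-$ are Lagrangian, and hence dual to each other. The $\iota$--invariant laminations form the $(+1)$--eigenspace in the first chart and the $(-1)$--eigenspace in the second. We choose dual bases, and take for $U$ and $U^*$ small convex cones around the two laminations.
\end{proof}

Note that $\overline U$ and $\overline{U^*}$ are disjoint. Call $w\in G$ \emph{admissible} if $w\overline U\subset U$ and $w^{-1}\overline{U^*}\subset U^*$. In that case
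$$\langle w\lambda,\eta\rangle=\langle\lambda,w^{-1}\eta\rangle\qquad\text{for }\lambda\in\overline U,\ \eta\in\overline{U^*}.$$
It follows that $w$ acts on $\overline U$ by a matrix $A_w$, and that $w^{-1}$ acts on $\overline{U^*}$ by its transpose. We have $\det A_w=\pm1$ because $w$ preserves $\mu$, and $\|A_w\|\lesssim|w|$. Products of admissible elements are admissible.

\subsection{Admissible elements}

The next lemma is in the spirit of Yang's construction of free semigroups \cite{Yang}. Let $G_t=\{g:e^{t-1}<|g|\leqslant e^t\}$.

\begin{Lemma}\label{schottky}\noindent
\begin{enumerate}
\item For all large $t$ there are $\gtrsim\#G_t$ admissible elements $w$ with $|w|\lesssim e^t$ and with pairwise disjoint cones $w\overline U$.
\item If $O\subset U$ and $O^*\subset U^*$ are open cones which meet $\ML^+$, then there is an admissible $w$ with $w\overline U\subset O$ and $w^{-1}\overline{U^*}\subset O^*$.
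\end{enumerate}
\end{Lemma}

\begin{proof}
For (1), put $O=U$ and $O^*=U^*$. Let $\phi_1$ and $\phi_2$ be pseudo-Anosov elements with attracting laminations in $O$ and $O^*$. Let $\zeta_1$ and $\zeta_2$ be their repelling laminations, of norm one.

\textbf{Step 1}: \textit{Central elements.} For a small constant $c>0$, call $g$ \emph{central} if
$$i(g\sigma,\zeta_1)\geqslant c|g|\qquad\text{and}\qquad i(g^{-1}\sigma,\zeta_2)\geqslant c|g|.$$
Choose $h_i\in G$ such that $h_i\zeta_i$ is not proportional to $\zeta_i$. By \eqref{ue} and compactness, we have $i(\xi,\zeta_i)+i(\xi,h_i\zeta_i)\gtrsim\|\xi\|$ for all $\xi\in\ML$. Apply this to the summands of $g\sigma$ and of $g^{-1}\sigma$. Multiplying $g$ on the right by a fixed element changes $i(g\sigma,\zeta_1)=\|g^{-1}\zeta_1\|$ by a bounded factor. So, for suitable $c$, one of $g$, $h_1^{-1}g$, $gh_2$, $h_1^{-1}gh_2$ is central. Hence there are at least $\#G_t/4$ central elements with $|g|\asymp e^t$.

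\textbf{Step 2}: \textit{There are conical neighborhoods $B_i$ of $\zeta_i$ such that $gB_2\cap B_1=\emptyset$ for all central $g$ of large norm.}

Otherwise there are central $g_j\to\infty$ and $\eta_j\to\zeta_2$ such that $g_j\eta_j/|g_j|$ converges to a multiple $\zeta$ of $\zeta_1$. We have
$$\|\zeta\|=\lim i(\eta_j,g_j^{-1}\sigma)/|g_j|\geqslant c.$$
Let $g_j\sigma/|g_j|\to\xi$. Then $i(\zeta,\xi)=\lim\|\eta_j\|/|g_j|^2=0$, whereas $i(\xi,\zeta_1)\geqslant c$. This is a contradiction.

\textbf{Step 3}: \textit{If $B_2$ is small enough, there is a finite set $E\subset G$ with the following property. If $g,g'$ are central, $|g|\asymp|g'|$ and $gB_2\cap g'B_2\neq\emptyset$, then $g^{-1}g'\in E$.}

Otherwise there are such pairs with $u_j=g_j^{-1}g_j'\to\infty$, and there are $\eta_j,\eta_j'\to\zeta_2$ with $u_j\eta_j'=s_j\eta_j$. By centrality, $s_j=\|g_j'\eta_j'\|/\|g_j\eta_j\|\asymp1$. Let $u_j\sigma/|u_j|\to\xi$. Then
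$$i(\xi,\zeta_2)=\lim\frac{\|\eta_j'\|}{s_j|u_j|}=0,$$
so $\xi=\zeta_2$ by \eqref{ue}. Centrality now gives
$$c\leqslant\liminf\frac{i(g_j^{-1}\sigma,u_j\sigma)}{|g_j||u_j|}=\liminf\frac{|g_j'|}{|g_j||u_j|}=0,$$
which is absurd.

\textbf{Step 4}: \textit{Conclusion.} By north--south dynamics, we can fix $m$ such that $\phi_2^{-m}\overline U\subset B_2$ and $\phi_1^{-m}\overline{U^*}\subset B_1$. We can also require that $\phi_1^m$ maps the complement of $B_1$ into $O$, and that $\phi_2^m$ maps the complement of $B_2$ into $O^*$. Let $g$ be central of large norm. By Step 2, the element $w=\phi_1^mg\phi_2^{-m}$ satisfies (2). Moreover $w\overline U\subset\phi_1^mgB_2$. By Step 3, each of these cones meets boundedly many of the others when $|g|\asymp e^t$. So a fixed proportion of the elements of Step 1 give pairwise disjoint cones, and (1) follows.
\end{proof}

\subsection{The lower bound}

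\begin{Proposition}\label{lower}
We have $\dim_H\ML^+\geqslant1+(D-1)\delta/D$. Moreover, for every curve $\gamma_0$,
$$\#\{\gamma\in G\cdot\gamma_0:\|\gamma\|\leqslant L\}=L^{\delta+o(1)}.$$
\end{Proposition}

\begin{proof}
By Corollary \ref{fat}, we can choose finitely many points of $\ML^+\cap U$ which do not lie on a common quadric, and finitely many points of $\ML^+\cap U^*$ which do not lie on a common hyperplane. Both properties are open. By Lemma \ref{schottky}(2), we obtain admissible elements $p_i$ and $q_j$ such that:
\begin{itemize}
\item the cones $p_i\overline U$ are pairwise disjoint, and no quadric meets all of them;
\item no hyperplane meets all of the cones $q_j^{-1}\overline{U^*}$.
\end{itemize}
Choose $t\to\infty$ along a sequence with $\#G_t=e^{(\delta+o(1))t}$. Replace each element $w$ given by Lemma \ref{schottky}(1) by one element $p_iwq_j$, making sure that every $i$ and every $j$ is used. Let $\cW$ be the resulting set of matrices. The cones $A\overline U$, $A\in\cW$, are still pairwise disjoint, and
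$$s(\cW)\geqslant\frac{\log\#\cW}{\log\max_{A\in\cW}\|A\|}\geqslant\delta-o(1).$$
The attractor $K$ meets every $p_i\overline U$, so it is not contained in a quadric. In the same way, the limit set $K^*\subset\PP(U^*)$ of the transposed matrices spans $\R^D$.

We check that $\cW$ is strongly irreducible. Suppose that a finite family of proper non-zero subspaces is invariant, and let $V$ be one of them. Since $K^*$ spans, there is a word $A$ such that the attracting vector of its transpose is not orthogonal to $V$. This means that $V$ is not contained in the repelling hyperplane of $A$. A power of $A$ preserves $V$, so the attracting point of $A$ lies in $\PP(V)$. The orbit of this point is dense in $K$, so $K$ lies in the union of the family. By Baire's theorem, the image of $K$ under some word lies in one subspace. Hence $K$ lies in a hyperplane, which is impossible.

Every point of $K$ is a limit of images of a point of $\ML^+\cap U$, so the cone over $K$ is contained in $\ML^+$. By Theorem \ref{deleo},
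$$\dim_H\ML^+\geqslant1+\dim_HK\geqslant1+\frac{D-1}{D}\,(\delta-o(1)).$$

For the second statement, the upper bound follows from Lemma \ref{short}. By north--south dynamics, $U$ contains a curve of $G\cdot\gamma_0$. The words of length $j$ in $\cW$ map it to $(\#\cW)^j$ distinct curves of norm $\lesssim(Ce^t)^j$, with $C$ independent of $t$. Letting $j$ and then $t$ tend to infinity gives the lower bound.
\end{proof}

\section{The thin part}\label{thin}

In this section we prove that $\delta<D$, and we obtain the upper bound of Theorem \ref{main}. The weight function below is that of Eskin--Mirzakhani \cite{EM}. A related estimate for non-orientable surfaces is in \cite{Khan}.

\subsection{Weighted coverings}

We argue by induction over all connected surfaces $Y$ with $\chi(Y)<0$, orientable or not. Let $D(Y)=\dim\cT(Y)$, and let $a_Y(R)$ be the number of $g\in\Mod(Y)$ with $d(o,go)\leqslant R$. The comparison \eqref{compare} holds on $Y$, and the counting results for filling multicurves give
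\begin{equation}\label{orbit}
a_Y(R)\lesssim e^{D(Y)R},\qquad a_N(R)=o(e^{DR}).
\end{equation}
See \cite{ES} in the orientable case and \cite[Theorem 2]{Gen} in the non-orientable case.

A point of $\cT(Y)$ is \emph{$\varepsilon$--thin} if it has a closed geodesic of length less than $\varepsilon$, and \emph{$\varepsilon$--thick} otherwise. Fix $\varepsilon_0$ smaller than the collar constant, and put
$$f(x)=\prod_\alpha\big(\varepsilon_0/\ell_x(\alpha)\big)^{1/2}\geqslant1,$$
where the product is over the \emph{two--sided} curves of length less than $\varepsilon_0$. For $A\subset\cT(Y)$, let $w_r(A)$ be the infimum of $\sum_jf(z_j)$ over the coverings of $A$ by closed balls $B(z_j,r)$. Finally, let
$$W_Y(R)=\sup_y\frac{w_r(B(y,R))}{f(y)},$$
where $r=r(Y)$ will be fixed below.

Let $\gamma$ be a curve of $Y$, and let $Y_\gamma$ be its complement. Let $\mathbb H_\gamma$ be the upper half plane with metric $|dz|/(2\,\mathrm{Im}\,z)$ if $\gamma$ is two--sided, and the imaginary axis in this half plane if $\gamma$ is one--sided. Products carry the sup metric.

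\begin{Theorem}[Minsky \cite{Min}]\label{product}
Fenchel--Nielsen coordinates give a homeomorphism
$$(\Pi_0,\Pi_1)\colon\cT(Y)\to\cT(Y_\gamma)\times\mathbb H_\gamma,\qquad \mathrm{Im}\,\Pi_1=1/\ell(\gamma).$$
There is $c=c(Y)$ such that, on the region where $\gamma$ is sufficiently short, this map changes distances by at most $c$.
\end{Theorem}

For non-orientable $Y$ one applies Minsky's theorem to the orientation cover, with an $\iota$--invariant marking. The fixed set of $\iota$ is then defined by equal lengths and opposite twists on the two lifts of a two--sided pants curve, and by zero twist on the lift of a one--sided one.

In the region of Theorem \ref{product}, the complement of $\gamma$ in $x$ embeds uniformly quasiconformally in $\Pi_0x$, as the complement of small cusp neighborhoods \cite[Theorem 2.1]{BMMS}. So the other short curves have comparable lengths in $x$ and in $\Pi_0x$. Therefore
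\begin{equation}\label{weight}
f(x)\asymp f(\Pi_0x)\,(\mathrm{Im}\,\Pi_1x)^{1/2}\quad\text{or}\quad f(x)\asymp f(\Pi_0x),
\end{equation}
according as $\gamma$ is two--sided or one--sided.

\begin{Proposition}\label{cover}
There is $r=r(Y)$ such that, for every $\theta\in(0,1)$, there is $C$ with
\begin{equation}\label{renewal}
W_Y(R)\leqslant C\sum_{u=0}^{\lfloor R\rfloor}(u+1)\,e^{(D(Y)-1+\theta)u}\,a_Y(R-u+C).
\end{equation}
In particular, by \eqref{orbit}, we have $W_Y(R)\lesssim e^{D(Y)R}$.
\end{Proposition}

\begin{proof}
The statement is trivial if $D(Y)=0$. Assume it for smaller dimensions. Let $r'\geqslant1$ be a radius which works for the components of all the surfaces $Y_\gamma$, and put $r=r'+c$. Write $\beta=D(Y)-1+\theta$.

\textbf{Step 1}: \textit{There are $\tau$ and $\varepsilon_1$ such that $w_r(B(y,\tau+r))<e^{\beta\tau}f(y)$ for every $\varepsilon_1$--thin $y$.}

Suppose that $\gamma$ is very short at $y$ in terms of $\tau$, so that all the points considered lie in the region of Theorem \ref{product}. The ball then maps into a product of two balls of radius $\tau'=\tau+r+c$. By induction, the first factor is covered by $r'$--balls of total weight $\lesssim e^{D(Y_\gamma)\tau}f(\Pi_0y)$.

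If $\gamma$ is one--sided, then $D(Y_\gamma)=D(Y)-1$, and the second factor is covered by $O(\tau)$ unit balls.

If $\gamma$ is two--sided, then $D(Y_\gamma)=D(Y)-2$. Normalize the center of the second factor to be $\sqrt{-1}$. This ball lies in the set where $|\log\mathrm{Im}\,z|\leqslant2\tau'$ and $(\mathrm{Re}\,z)^2\leqslant2e^{2\tau'}\,\mathrm{Im}\,z$. Its part at height $\asymp e^v$ is covered by $O(e^{\tau-v/2})$ unit balls, each of weight $\asymp e^{v/2}$. Summing over the integers $v$ gives a total weight $\lesssim\tau e^\tau$, relative to the weight of the center.

In both cases \eqref{weight} gives
$$w_r(B(y,\tau+r))\lesssim\tau e^{(D(Y)-1)\tau}f(y).$$
The constant does not depend on $\tau$, nor on $\gamma$, since there are finitely many types of curves. We choose $\tau$ large, and then $\varepsilon_1$ small.

\textbf{Step 2}: \textit{Thin segments.} Let $\varepsilon=\varepsilon_1e^{-2r}/2$. By Wolpert's inequality, a point within $r$ of the closure of the $\varepsilon$--thin part is $\varepsilon_1$--thin. Let $E(y,R)$ be the union of $B(y,r)$ and of the endpoints of the geodesic segments of length at most $R$ which start in $B(y,r)$ and have $\varepsilon$--thin interior. We claim that
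\begin{equation}\label{excursion}
w_r(E(y,R))\lesssim e^{\beta R}f(y).
\end{equation}
For each $\varepsilon_1$--thin point $z$, fix a covering of $B(z,\tau+r)$ as in Step 1, with set of centers $Z(z)$. Divide a segment as above into $p=\lceil R/\tau\rceil$ equal parts, with division points $x_0,\dots,x_p$, and put $z_0=y$. If $d(z_j,x_j)\leqslant r$, then $z_j$ is $\varepsilon_1$--thin, so there is $z_{j+1}\in Z(z_j)$ with $d(z_{j+1},x_{j+1})\leqslant r$. The sum of $f(z_p)$ over all such chains is at most $e^{\beta\tau p}f(y)$. This proves the claim.

\textbf{Step 3}: \textit{General segments.} By Mumford's compactness theorem, the $\varepsilon$--thick part is covered by $r$--balls centered on a finite union $\mathcal O$ of orbits. The function $f$ is bounded on $\mathcal O$.

Let $x\in B(y,R)$. If $[y,x]$ has no $\varepsilon$--thick point, then $x\in E(y,R)$. Otherwise let $x'$ and $x''$ be its first and last $\varepsilon$--thick points. Put $u_1=\lfloor d(y,x')\rfloor$ and $u_2=\lfloor d(x'',x)\rfloor$. By \eqref{excursion}, and since $f\geqslant1$, the point $x'$ lies in one of $O(e^{\beta u_1}f(y))$ balls of radius $r$. Given this ball, $x''$ is within $r$ of one of $O(a_Y(R-u_1-u_2+C))$ points $z\in\mathcal O$. Finally $x\in E(z,u_2+1)$, and this set has weight $O(e^{\beta u_2})$. Summing over $u_1$ and $u_2$ gives \eqref{renewal}.
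\end{proof}

\begin{Corollary}\label{rate}
We have $\delta<D$, and $W_N(R)\lesssim e^{(\delta+\theta)R}$ for every $\theta>0$.
\end{Corollary}

\begin{proof}
By \eqref{orbit}, \eqref{renewal} and dominated convergence, we have $W_N(R)=o(e^{DR})$. So there is $\tau$ with $W_N(\tau+r)<e^{D\tau}$. Since $\cT(N)$ is a geodesic space,
$$W_N(R+\tau)\leqslant W_N(R)\,W_N(\tau+r).$$
Hence $W_N$ has exponential growth rate less than $D$. An $r$--ball contains $go$ for boundedly many $g$, so $a_N\lesssim W_N$. By \eqref{compare}, we get $\delta<D$.

The second statement follows from \eqref{renewal}, because $a_N(R)\lesssim e^{(\delta+\theta)R}$ and $\delta>D-1$.
\end{proof}

\subsection{The upper bound}

For a one--sided curve $\alpha$, let $b_\alpha(\lambda)\geqslant0$ be the weight of $\alpha$ as a leaf of $\lambda$. In the Dehn--Thurston coordinates of a pants decomposition of $N$ \cite{PP}, a two--sided pants curve has two coordinates, its intersection number and a twist. A one--sided pants curve $\alpha$ has a single coordinate, whose positive and negative parts are $i(\cdot,\alpha)$ and $b_\alpha$, up to constant factors.

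Thus $b_\alpha$ is piecewise linear, and it vanishes on $\ML^+$. There are finitely many types of curves, and $b_{g\alpha}=b_\alpha\circ g^{-1}$. So Lemma \ref{short} shows that
\begin{equation}\label{lip}
b_\alpha\text{ is }O(\|\alpha\|)\text{--Lipschitz, uniformly in }\alpha.
\end{equation}

For $z\in\cT(N)$, choose a pants decomposition $\alpha_1,\dots,\alpha_p$ of bounded length which contains all the curves shorter than $\varepsilon_0$. For a constant $C$, let $Q_z$ be the set of $\lambda$ such that $|\lambda|_z\leqslant C$ and $b_{\alpha_i}(\lambda)\leqslant C$ for every one--sided $\alpha_i$.

\begin{Lemma}\label{box}
For fixed $C$, we have $\mu(Q_z)\lesssim f(z)$.
\end{Lemma}

\begin{proof}
For each two--sided $\alpha_i$, let $\beta_i$ be a shortest curve which crosses $\alpha_i$ minimally and misses the other pants curves. The extremal length estimates of \cite[Section 4]{Min}, applied on $S$, give $|\alpha_i|_z\lesssim1$ and $|\beta_i|_z\lesssim\ell_z(\alpha_i)^{-1/2}$. Use the curves $\beta_i$ as origins for the twists $t_i$. Up to $G$ there are finitely many such systems of coordinates. So, with uniform constants, $\mu$ is comparable to their Lebesgue measure, and
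$$|t_i(\lambda)|\lesssim i(\lambda,\beta_i)+\sum_ji(\lambda,\alpha_j).$$
By \eqref{ext}, on $Q_z$ we have $i(\lambda,\alpha_j)\lesssim1$ for all $j$, and $|t_i|\lesssim\ell_z(\alpha_i)^{-1/2}$. The coordinates of the one--sided curves are bounded. The volume of this box is $\lesssim f(z)$.
\end{proof}

\begin{Proposition}\label{upper}
We have $\overline{\dim}_B\,\ML^+\leqslant(D+\delta)/2$.
\end{Proposition}

\begin{proof}
Let $\Lambda=\{\lambda\in\ML^+:1\leqslant\|\lambda\|\leqslant2\}$. Let $\theta>0$, let $T$ be large, and put $\rho=e^{-2T}$. By Corollary \ref{rate}, we can cover $B(o,T)$ by balls $B(z_j,r)$ with $d(o,z_j)\leqslant T+r$ and
$$\sum_jf(z_j)\lesssim e^{(\delta+\theta)T}.$$

Suppose that $\lambda\in\Lambda$ and $\dist(\lambda,\lambda')\leqslant\rho$. The point at time $T$ on the ray determined by $\lambda$ is within $r$ of some $z=z_j$, so $|\lambda|_z\lesssim e^{-T}$. By \eqref{ext} we have $\|\zeta\|\lesssim e^T|\zeta|_z$ for all $\zeta$, and therefore
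$$|\lambda'|_z\leqslant|\lambda|_z+\max_{|\zeta|_z=1}|i(\lambda',\zeta)-i(\lambda,\zeta)|\lesssim e^{-T}+e^T\rho\lesssim e^{-T}.$$
The pants curves of $z$ satisfy $\|\alpha_i\|\lesssim e^T$. If $\alpha_i$ is one--sided, then $b_{\alpha_i}(\lambda)=0$, so \eqref{lip} gives $b_{\alpha_i}(\lambda')\lesssim e^T\rho=e^{-T}$. Hence $e^T\lambda'\in Q_z$, for a suitable fixed $C$.

By Lemma \ref{box}, the $\rho$--neighborhood of $\Lambda$ has Thurston measure at most
$$e^{-DT}\sum_j\mu(Q_{z_j})\lesssim e^{(\delta+\theta-D)T}=\rho^{(D-\delta-\theta)/2}.$$
Balls of radius $\rho$ have measure $\asymp\rho^D$, so $\overline{\dim}_B\,\Lambda\leqslant(D+\delta+\theta)/2$. The same bound follows for the bounded part of $\ML^+$ by scaling. We let $\theta$ tend to $0$.
\end{proof}

\subsection{Proof of Theorems \ref{main} and \ref{growth}}

Proposition \ref{many} and Corollary \ref{rate} give $D-1<\delta<D$. We have
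$$1+\frac{D-1}{D}\,\delta=\delta+\frac{D-\delta}{D}\qquad\text{and}\qquad\frac{D+\delta}{2}=\delta+\frac{D-\delta}{2},$$
so Propositions \ref{lower} and \ref{upper} give the two bounds of Theorem \ref{main}. Both bounds lie strictly between $\delta$ and $D$. Since $\ell_X\asymp\|\cdot\|$, Theorem \ref{growth} follows from Theorem \ref{main} and the second statement of Proposition \ref{lower}. \qed

\end{document}
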